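\documentclass[12pt]{amsart}

\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\newcommand{\restr}{\restriction}
\newcommand{\sub}{\subseteq}
\newcommand{\cc}{\twoheadrightarrow}
\newcommand{\mbb}{\mathbb}
\newcommand{\CC}{{\rm CC}_4}
\newcommand{\cp}{\operatorname{cp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\id}{{\rm id}}
\renewcommand{\thesubsection}{\alph{subsection}}
\numberwithin{equation}{section}

\begin{document}

\title[Chang's conjecture for quadruples]{Chang's conjecture for quadruples and Martin's Maximum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  The transfer property
  $(\omega_4,\omega_3,\omega_2,\omega_1)\cc(\omega_3,\omega_2,\omega_1,\omega)$
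  is shown to be consistent, relative to a large cardinal slightly
  stronger than a $3$-huge cardinal. This answers a question of
  Foreman. The corresponding property above a given regular cardinal
  $\nu$ is obtained by $\nu$-directed-closed forcing. As an
  application,
  $(\aleph_6,\aleph_5,\aleph_4,\aleph_3)\cc(\aleph_5,\aleph_4,\aleph_3,\aleph_2)$
  is independent of Martin's Maximum.
\end{abstract}

\maketitle

\section{Introduction}

Chang's conjecture has become harder to force with every cardinal added
to it. Silver obtained $(\omega_2,\omega_1)\cc(\omega_1,\omega)$ from
an Erd\H{o}s cardinal. Kunen's collapse of a huge cardinal
\cite{Kunen} gives $(\nu^{++},\nu^+)\cc(\nu^+,\nu)$ for a prescribed
regular $\nu$, and in 1982 Foreman \cite{F82} reached
$(\omega_3,\omega_2,\omega_1)\cc(\omega_2,\omega_1,\omega)$ from a
$2$-huge cardinal. For quadruples this method runs into what Foreman
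calls ghost coordinates \cite[p.~1040]{F10}. The master condition for
one collapse is built from a generic for the collapse below it. That
generic has to be supplied by an extra coordinate computed in an inner
model, and the extra coordinates need master conditions of their own.
Eskew and Shioya \cite{ES} simplified the proof for triples, described
the difficulty in detail, and recorded the case of quadruples as open.
Transfer properties have also been studied in the presence of Martin's
Maximum: K\"onig \cite{Koenig} used indestructibility arguments to show
that ${\rm MM}$ is consistent with their failure above $\aleph_2$. We
settle the problem for quadruples, by a forcing closed enough to
preserve ${\rm MM}$.

\begin{thm}\label{main}
  Let $j:V\to N$ be an elementary embedding with critical point
  $\kappa_0$, put $\kappa_{n+1}=j(\kappa_n)$, and assume that $N$ is
  closed under sequences of length $\kappa_3^+$. Then for every
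  infinite regular $\nu<\kappa_0$ there is a $\nu$-directed-closed
  forcing which forces
  $$(\nu^{+4},\nu^{+3},\nu^{+2},\nu^+)\cc(\nu^{+3},\nu^{+2},\nu^+,\nu).$$
  If ${\rm GCH}$ holds in $V$, then it holds in the extension.
\end{thm}

Closure under $\kappa_3$-sequences would say that $\kappa_0$ is
$3$-huge, and any $4$-huge embedding satisfies the hypothesis.

We start from a plain product of four collapses and read the entries of
the generic sequences as terms. These terms are evaluated along many
elementary embeddings, and the final model retains only the values. The
master condition is a term which has to be correct along all these
embeddings at once. Evaluated along $\sigma$, it refers to the
evaluation along $\sigma(j)$, so the main task is to find a family of
embeddings that is closed under this operation. Section
\ref{sec:forcing} defines the family and the forcing, and Section
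\ref{sec:master} proves the closure. In Section \ref{sec:transfer} we
prove Theorem \ref{main} and apply it. We never lift $j$ itself. The
required substructure comes from the hull of the range of $j$ together
with $V_{\kappa_1}$.

Several ingredients are borrowed. Term forcing is due to Laver and was
developed by Foreman \cite{F83}; projections from products of term
forcings are the main tool of \cite{ES}. Enlarging the range of an
embedding by a small set, which is then collapsed, follows
\cite{LMS} and \cite{EH}. Overwriting part of a generic is a device of
Woodin (see \cite{Cummings}), and the operation $\sigma(\tau)$ on
embeddings is the one studied by Laver \cite{Laver}. We refer to
\cite{Kanamori} for large cardinals and to \cite{Cummings} for forcing.
The rest of the introduction collects the definitions and known results
that we use.

\begin{definition}
  For an infinite cardinal $\nu$, let $\CC(\nu)$ be the transfer
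  property displayed in Theorem \ref{main}. It says that every
  structure for a countable language with universe $\nu^{+4}$ has an
  elementary substructure $Y$ such that $|Y\cap\nu^{+(i+1)}|=\nu^{+i}$
  for all $i<4$.
\end{definition}

\begin{definition}
  An {\em embedding} is a function $\sigma$ whose domain is $V_\alpha$
  for some inaccessible $\alpha$, and such that
  $\sigma\restr V_\xi:V_\xi\to V_{\sigma(\xi)}$ is elementary for all
  $\xi<\alpha$. Its {\em rank} is $\rk\sigma=\sup\sigma[\alpha]$, and
  its critical point, if there is one, is denoted by $\cp(\sigma)$.
\end{definition}

The range of $\sigma$ is contained in $V_{\rk\sigma}$, and
$\sigma\in V_\eta$ implies $\rk\sigma<\eta$. Compositions of embeddings
are embeddings, and so are restrictions to inaccessible ranks. If
$\tau\in\dom\sigma$ is an embedding, then by elementarity $\sigma(\tau)$
is an embedding with domain $\sigma(\dom\tau)$, and
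$$\sigma(\tau)(\sigma(x))=\sigma(\tau(x)),\qquad
\cp(\sigma(\tau))=\sigma(\cp(\tau)).$$

Forcing notions may be preorders. An order-preserving map $\pi$ which
preserves the largest condition is a {\em projection} if whenever
$q\leq\pi(p)$ there is $r\leq p$ with $\pi(r)\leq q$. In this case
preimages of dense open sets are dense open, and the image of a generic
filter generates a generic filter.

The next three results are needed only in Section
\ref{sec:transfer}\ref{subsec:MM}. The Game Reflection Principle
${\rm GRP}$ that appears in the second is equivalent to the generic
supercompactness of $\omega_2$ by $\sigma$-closed forcing (see
\cite{Koenig}).

\begin{thm}[Larson \cite{Larson}]\label{larson}
  ${\rm MM}$ is preserved by $\omega_2$-directed-closed
  forcing.\hfill\qed
\end{thm}

\begin{thm}[K\"onig \cite{Koenig}]\label{koenig}
  Let $\kappa$ be supercompact.
  \begin{enumerate}
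  \item There is a forcing extension in which ${\rm MM}$ holds and the
    property $(\aleph_{m+1},\aleph_m)\cc(\aleph_{n+1},\aleph_n)$ fails
    for all $1<n<m<\omega$.
  \item ${\rm GRP}$ holds after forcing with
    ${\rm Col}(\omega_1,{<}\kappa)$ followed by any
    $\omega_2$-directed-closed forcing.\hfill\qed
  \end{enumerate}
\end{thm}

\begin{thm}[Gitik \cite{Gitik}]\label{gitik}
  If $W$ is an inner model of ${\rm ZFC}$ and some real is not in $W$,
  then $[\omega_2]^\omega\setminus W$ is stationary.\hfill\qed
\end{thm}

\section{Collapses evaluated along embeddings}\label{sec:forcing}

In this section and the next, $\kappa_0<\dots<\kappa_4$ are arbitrary
inaccessible cardinals, and we write $H_n$ for $V_{\kappa_n}$. For
$1\leq n\leq4$ let $\mbb{Q}_n$ be the set of all sequences of length
less than $\kappa_{n-1}^+$ with entries in $H_n$, ordered by
end-extension. So $\mbb{Q}_n\sub H_n$ is $\kappa_{n-1}^+$-closed and
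has size $\kappa_n$. Put
$$\mbb{Q}=\mbb{Q}_1\times\mbb{Q}_2\times\mbb{Q}_3\times\mbb{Q}_4,$$
and let $G=G_1\times\dots\times G_4$ be generic for $\mbb{Q}$. All
embeddings, terms and conditions below belong to the ground model, and
$V_\eta$ refers to the ground model.

\subsection{Terms and points}

\begin{definition}
  An {\em atom} is a triple $\langle\tau,\beta,p\rangle\in H_4$, where
  $\tau$ is an embedding and $\beta,p\in\dom\tau$ are an ordinal and a
  sequence, respectively. In Definition \ref{recursion} we declare
  certain atoms to be {\em true}. Every set $z$ can then be read as a
  term, with value
  $$\val(z)=\{v:(a,v)\in z\text{ for some set $a$ of true atoms}\}.$$
  For a sequence $p$ let
  $\|p\|=\langle\val(p(\xi)):\xi\in\dom p\rangle$.
\end{definition}

Note that $\val(\{(\emptyset,v)\})=\{v\}$ and that $\val$ commutes with
unions. For $p\in V_\eta$, the sequence $\|p\|$ depends only on which
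atoms in $V_\eta$ are true.

\begin{definition}
  For $n\in\{2,3,4\}$, the identity $\id_n$ on $H_n$ is a {\em point of
    level $n$}. For $n\in\{2,3\}$, the other points of level $n$ are
  the embeddings $\sigma\in H_4$ with domain $H_n$ such that
  $$\cp(\sigma)\geq\kappa_0\quad\text{and}\quad
  \sigma(\kappa_{n-1})\in\{\kappa_n,\dots,\kappa_3\}.$$
  A {\em marker} is an embedding $e\in H_3$ with domain $H_2$ such that
  $\cp(e)=\kappa_0$ and $e(\kappa_0)=\kappa_2$. In particular
  $\kappa_2<e(\kappa_1)<\kappa_3$.
\end{definition}

Some points will be called {\em active}, among them the identities. If
$\sigma$ is an active point of level $n$, we put
$$F_\sigma=\bigcup_{p\in G_n}\|\sigma(p)\|,\qquad
R_\sigma=\{p\in\mbb{Q}_n:\|\sigma(p)\|\sub F_\sigma\}.$$
Thus $F_\sigma$ is the $n$-th generic sequence evaluated along
$\sigma$, and $R_\sigma\supseteq G_n$ consists of the conditions that
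agree with it. For an ordinal $\eta$ let $R^\eta_1=G_1$, and for
$n\geq2$ let
$$R^\eta_n=\{p\in\mbb{Q}_n:p\in R_\sigma\text{ for all active
  $\sigma$ of level $n$ and rank }{<}\eta\}.$$
These sets decrease as $\eta$ increases. Finally, suppose that
$F_{\id_3}$ has an entry $\{e\}$, where $e$ is a marker and
$e(\kappa_1)=\beta$. Then $e_\beta$ denotes the marker in the first
such entry. Otherwise $e_\beta$ does not exist.

\begin{definition}\label{recursion}
  A point $\sigma$ of level $n$ and rank $\eta$ is {\em active} if for
  each $m$ with $1\leq m<n$ one of the following holds, where
  $\beta=\sigma(\kappa_{m-1})$.
  \begin{enumerate}
  \item[(A1)] $\sigma\restr H_m$ is the identity.
  \item[(A2)] $\beta=\kappa_{k-1}$ for some $k$ with $m<k\leq3$, and
    $\sigma[R^\eta_m]\sub R^\eta_k$.
  \item[(A3)] $e=e_\beta$ exists and $e[G_1]\sub R^\eta_3$. Moreover,
    either $m=2$ and $\sigma\restr H_2=e$, or $m=1$ and
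    $\sigma[G_1]\sub e[R^\eta_2]$.
  \end{enumerate}
  An atom $\langle\tau,\beta,p\rangle$ is {\em true} if one of the
  following holds.
  \begin{enumerate}
  \item[(T1)] $\beta=\kappa_0$ and $p\in G_1$.
  \item[(T2)] $\beta=\kappa_{k-1}$ for some $k\in\{2,3\}$ with
    $H_k\sub\dom\tau$, the map $\rho=\tau\restr H_k$ is an active
    point, and $p\in R_\rho$.
  \item[(T3)] $H_3\sub\dom\tau$, the marker $e=e_\beta$ exists, the map
    $\rho=\tau\circ e$ is an active point, and $p=e(q)$ for some
    $q\in R_\rho$.
  \end{enumerate}
\end{definition}

This is a recursion on the rank of points. Suppose that we know the
active points $\rho$ of rank less than $\eta$ and their sequences
$F_\rho$. An atom $\langle\tau,\beta,p\rangle\in V_\eta$ refers only to
a point $\rho$ with $\rk\rho\leq\rk\tau<\eta$, and in case (T3) to
$\id_3$, whose rank is then $\kappa_3\leq\rk\tau$. So we know which
atoms in $V_\eta$ are true. This determines $\|\sigma(p)\|$ for all
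points $\sigma$ of rank $\eta$. It also determines whether $\sigma$ is
active. Indeed, (A3) can apply only if $\kappa_2<\beta<\kappa_3$, and
then $\sigma(\kappa_{n-1})=\kappa_3$, so that $\eta>\kappa_3$.

\subsection{The projected forcing}

For $p=(p_1,\dots,p_4)\in\mbb{Q}$, let $G^p$ be the filter obtained
from $G$ by overwriting the beginning of the $n$-th generic sequence
with $p_n$, for each $n$. It is generic and contains $p$. To see this,
take $r\in G$ whose coordinates have the same lengths as those of $p$.
Overwriting is an isomorphism from the cone below $r$ onto the cone
below $p$.

\begin{lemma}\label{surgery}
  Assume that $p_n\in R^\eta_n$ for all $n$. Then $G$ and $G^p$
  determine the same true atoms in $V_\eta$, the same active points of
  rank at most $\eta$, and the same $F_\sigma$ for the active points of
  rank less than $\eta$.
\end{lemma}
\begin{proof}
  Since $p_1\in G_1$, the first coordinate is unchanged. We follow the
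  recursion. Let $\sigma$ be an active point of level $n$ and rank
  $\zeta<\eta$, and suppose that $G$ and $G^p$ agree on the atoms in
  $V_\zeta$. We only have to check that they give the same $F_\sigma$.
  Let $q\in G_n$ be at least as long as $p_n$, and let $q'$ be $q$
  overwritten with $p_n$. Then $\sigma(q')$ is $\sigma(q)$ overwritten
  with $\sigma(p_n)$. Both $\|\sigma(q)\|$ and $\|\sigma(p_n)\|$ are
  initial segments of $F_\sigma$, so
  $\|\sigma(q')\|=\|\sigma(q)\|$. Taking the union over all such $q$
  gives the result.
\end{proof}

\begin{definition}
  Let $R_n=R_n^{\kappa_4+1}$ and $R=R_1\times\dots\times R_4$, and let
  $\dot R$ be the canonical $\mbb{Q}$-name for $R$. Define
  $$p\leq^*q\quad\text{iff}\quad p\Vdash_{\mbb{Q}}\check q\in\dot R,$$
  and let $\mbb{P}=(\mbb{Q},\leq^*)$.
\end{definition}

\begin{lemma}\label{projection}
  The relation $\leq^*$ is a preorder, the identity is a projection
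  from $\mbb{Q}$ to $\mbb{P}$, and $R$ is the $\mbb{P}$-generic filter
  generated by $G$. In $V[R]$ we have
  $|\kappa_n|\leq(\kappa_{n-1}^+)^V$ for $n=2,3,4$.
\end{lemma}
\begin{proof}
  Since $G\sub R$, $p\leq q$ implies $p\leq^*q$. If $p\in R$, then by
  Lemma \ref{surgery} the generic $G^p$ gives the same set $R$. Hence
  $p\in R$ and $p\leq^*q$ imply $q\in R$, and it follows that $\leq^*$
  is transitive. Now suppose $q\leq^*p$ and take $G$ containing $q$.
  Then $p\in R$, so $G^p$ contains $p$ and puts $q$ into $R$. Some
  $r\in G^p$ with $r\leq p$ forces this, that is, $r\leq^*q$. So the
  identity is a projection. By the truth lemma,
  $R=\{q:p\leq^*q\text{ for some }p\in G\}$.

  For the last statement, consider the set of pairs $(\xi,v)$ such that
  $p_n(\xi)=\{(\emptyset,v)\}$ for some $p\in R$. It belongs to $V[R]$.
  It is a function, because each such pair satisfies
  $F_{\id_n}(\xi)=\{v\}$. By density its range is $H_n$.
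\end{proof}

\begin{lemma}\label{directed}
  $\mbb{P}$ is $\kappa_0$-directed-closed.
\end{lemma}
\begin{proof}
  Let $\{p^i:i<\chi\}$ be $\leq^*$-directed, where $\chi<\kappa_0$. The
  first coordinates $p^i_1$ are pairwise compatible, and we let $p_1$
  be their union. For $n\geq2$ let $p_n$ be the sequence with domain
  $\bigcup_i\dom p^i_n$ given by
  \begin{equation}\label{eq:union}
    p_n(\xi)=\bigcup\{p^i_n(\xi):i<\chi\text{ and }\xi\in\dom p^i_n\}.
  \end{equation}
  Suppose $p\in G$. We show by induction on $\eta$ that
  $p^i_n\in R^\eta_n$ for all $i$ and $n$. This gives $p\leq^*p^i$ for
  all $i$.

  Assume the statement for $\eta$, and let $\sigma$ be an active point
  of level $n$ and rank $\eta$. Given $i,i'<\chi$, choose a member $r$
  of the family with $r\leq^*p^i,p^{i'}$. Lemma \ref{surgery} applies
  to $r$. So $\sigma$ is active with respect to $G^r$, and the
  sequences $\|\sigma(p^i_n)\|$ and $\|\sigma(p^{i'}_n)\|$ are the same
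  for $G$ and for $G^r$. With respect to $G^r$ both are initial
  segments of $F_\sigma$, so they are compatible. Since $\sigma$ fixes
  all ordinals up to $\chi$, the sequence $\sigma(p_n)$ is obtained
  from the sequences $\sigma(p^i_n)$ by the rule (\ref{eq:union}).
  Therefore
  $$\bigcup_{i<\chi}\|\sigma(p^i_n)\|=\|\sigma(p_n)\|\sub F_\sigma,$$
  and every $p^i_n$ is in $R_\sigma$.
\end{proof}

\section{Master conditions}\label{sec:master}

\begin{definition}
  Let $\tau$ be an embedding, let $\beta\in\dom\tau$ be an infinite
  cardinal, and put $\delta=\sup\tau[\beta^+]$. The {\em master term}
  $t(\tau,\beta)$ is the following sequence of length $\delta+1$. For
  $\xi<\delta$, its $\xi$-th entry is the set of all pairs
  $$(a\cup\{\langle\tau,\beta,p\rangle\},\,v)$$
  such that $p\in\dom\tau$ is a sequence, $\xi\in\dom\tau(p)$ and
  $(a,v)\in\tau(p)(\xi)$. Its last entry is $\{(\emptyset,\tau)\}$.
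\end{definition}

This definition does not mention $\kappa_0,\dots,\kappa_4$. So for
every embedding $\sigma$ with $\tau\in\dom\sigma$ we have
\begin{equation}\label{eq:uniform}
  \sigma(t(\tau,\beta))=t(\sigma(\tau),\sigma(\beta)).
\end{equation}

\begin{lemma}\label{value}
  If the atom $\langle\tau,\beta,p\rangle$ is true, then
  $\|\tau(p)\|\sub\|t(\tau,\beta)\|$.
\end{lemma}
\begin{proof}
  For $\xi<\delta$, the $\xi$-th entry of $\|t(\tau,\beta)\|$ is the
  union of the $\xi$-th entries of the sequences $\|\tau(p')\|$, where
  $\langle\tau,\beta,p'\rangle$ is true. These sequences are pairwise
  compatible. In case (T1) this holds because $G_1$ is a chain, and in
  cases (T2) and (T3) they are all initial segments of $F_\rho$. In
  each case $p$ has length less than $\beta^+$, so $\tau(p)$ has length
  less than $\delta$.
\end{proof}

\begin{lemma}\label{marked}
  Let $e$ be a marker and $\beta=e(\kappa_1)$. If
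  $t(e,\kappa_0)\in R_{\id_3}$, then $e_\beta=e$.
\end{lemma}
\begin{proof}
  The sequence $\|t(e,\kappa_0)\|$ is an initial segment of
  $F_{\id_3}$, and its last entry is $\{e\}$. The earlier entries are
  subsets of $V_\beta$, since $e(p)\in V_\beta$ for all $p\in G_1$. No
  marker that sends $\kappa_1$ to $\beta$ belongs to $V_\beta$.
\end{proof}

\begin{definition}
  Let $(m,l)$ be one of the pairs $(1,2)$, $(2,3)$, $(3,4)$, $(1,3)$.
  An {\em $(m,l)$-shift} is an embedding $\tau\in H_l$ with domain
  $H_{l-1}$ such that $\tau(\kappa_{m-1})=\kappa_{l-1}$ and one of the
  following holds.
  \begin{enumerate}
  \item[(S1)] $\cp(\tau)=\kappa_{m-1}$.
  \item[(S2)] $m\geq2$ and $\tau\restr H_{m-1}$ is an $(m-1,m)$-shift.
  \end{enumerate}
  We write $t_\tau$ for $t(\tau,\kappa_{m-1})$. The shift $\tau$ is
  {\em $\eta$-certified} if $t_\tau\in R^\eta_l$ and, in case (S2),
  $\tau\restr H_{m-1}$ is $\eta$-certified.
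\end{definition}

The $(1,3)$-shifts are exactly the markers. An $(m,l)$-shift $\tau$
sends $\kappa_{m-1}^+$ to $\kappa_{l-1}^+$. Hence it maps $\mbb{Q}_m$
into $\mbb{Q}_l$, and $t_\tau\in\mbb{Q}_l$. An $\eta$-certified shift
is $\zeta$-certified for all $\zeta<\eta$.

The next theorem is the core of the paper. The chart may help in
reading its proof. It lists the four kinds of active points of level
$3$ other than the identity, and for each kind the point to which the
master term of a $(2,3)$-shift $\tau$ of type (S2) refers when it is
evaluated along $\sigma$.

\medskip
\begin{center}
\begin{tabular}{ll|l}
  & $\sigma$ sends $\kappa_0,\kappa_1$ to & $\sigma(t_\tau)$ refers to\\
  \hline
  (1) & $\kappa_1,\kappa_2$ & $\sigma(\tau)$, of kind (2)\\
  (2) & $\kappa_0,\kappa_2$ & $\sigma(\tau)$, of kind (3)\\
  (3) & $\kappa_2,\beta$ with $\kappa_2<\beta<\kappa_3$ &
  $\sigma\circ\tau$, of level $2$, found through $e_\beta$\\
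  (4) & $\kappa_0,\kappa_1$ & $\sigma\circ\tau$, of level $2$
\end{tabular}
\end{center}
\medskip

\begin{thm}\label{master}
  If $\tau$ is an $\eta$-certified $(m,l)$-shift, then
  $\tau[R^\eta_m]\sub R^\eta_l$.
\end{thm}
\begin{proof}
  We use induction on $\eta$, for all shifts simultaneously. Let
  $q\in R^\eta_m$, and let $\sigma$ be an active point of level $l$ and
  rank $\zeta<\eta$. We must show that $\tau(q)\in R_\sigma$. Put
  $$\tau'=\sigma(\tau),\qquad\beta=\sigma(\kappa_{m-1}),\qquad
  \lambda=\sigma(\kappa_{l-1}).$$
  Then $\tau'\in V_\zeta$ is an embedding with domain $V_\lambda$, and
  $\beta<\tau'(\beta)=\lambda$. Since $\sigma$ is a point,
  $\lambda\in\{\kappa_1,\kappa_2,\kappa_3\}$. It suffices to show that
  \begin{equation}\label{eq:atom}
    \text{the atom $\langle\tau',\beta,\sigma(q)\rangle$ is true.}
  \end{equation}
  Indeed, Lemma \ref{value}, equation (\ref{eq:uniform}) and
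  $t_\tau\in R_\sigma$ then give
  $$\|\sigma(\tau(q))\|=\|\tau'(\sigma(q))\|\sub\|t(\tau',\beta)\|
  =\|\sigma(t_\tau)\|\sub F_\sigma.$$

  We distinguish cases according to which clause of Definition
  \ref{recursion} holds for $\sigma$ and $m$. The embeddings $\rho$
  that occur below belong to $H_4$, fix $H_0$ pointwise, and have rank
  $\zeta'\leq\rk\tau'<\zeta$. So the induction hypothesis is available
  at $\zeta'$. Also, once $\rho$ is known to be an active point of
  level $k$, we have $R^\eta_k\sub R^\zeta_k\sub R_\rho$.

  \medskip
  {\bf Case 1:} (A1) holds. Then $\beta=\kappa_{m-1}$ and
  $\sigma(q)=q$. If $m=1$, then (\ref{eq:atom}) holds by (T1). So let
  $m\geq2$. Then $l=m+1$, and
  $$\rho=\tau'\restr H_m=\sigma\circ\tau$$
  sends $\kappa_{m-1}$ to $\lambda$, so it is a point of level $m$. As
  $\tau$ maps $H_{m-1}$ into $H_m$, the embeddings $\rho$ and $\tau$
  agree on $H_{m-1}$. Hence, for $1\leq m'<m$, the map
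  $\rho\restr H_{m'}$ is either the identity or an $\eta$-certified
  $(m',m'+1)$-shift. In the first case (A1) holds for $\rho$ and $m'$.
  In the second case (A2) holds, by the induction hypothesis at
  $\zeta'$. So $\rho$ is active, $q\in R_\rho$, and (\ref{eq:atom})
  holds by (T2).

  \medskip
  {\bf Case 2:} (A2) holds. So $\beta=\kappa_{k-1}$ with $m<k\leq3$,
  and $\sigma(q)\in R^\zeta_k$. Since $\lambda>\beta$, we have
  $\lambda\geq\kappa_k$, and $\rho=\tau'\restr H_k$ is a point of level
  $k$. By (T2) it is enough to show that $\rho$ is active.

  If $\tau$ satisfies (S1), then $\cp(\rho)=\kappa_{k-1}$, and (A1)
  holds for $\rho$ and every $m'<k$.

  Now let $\tau$ satisfy (S2). Then $m=2$ and $k=l=3$, so
  $\sigma(\kappa_1)=\kappa_2$ and $\sigma(\kappa_2)=\kappa_3$. As
  $\sigma$ is active and $\sigma(\kappa_0)<\kappa_2$, we have
  $\sigma(\kappa_0)\in\{\kappa_0,\kappa_1\}$. Consider the
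  $(1,2)$-shift $\tau_1=\tau\restr H_1$ and put
  $$\pi=\sigma(\tau_1)=\rho\restr H_2.$$
  Then $\pi\in H_3$, its critical point is $\sigma(\kappa_0)$, and it
  sends its critical point to $\kappa_2$. So $\pi$ is a $(2,3)$-shift
  or a $(1,3)$-shift, and it satisfies (S1). Since
  $t_{\tau_1}\in R^\eta_2\sub R^\zeta_2$, equation (\ref{eq:uniform})
  and (A2) for $\sigma$ give
  $$t_\pi=\sigma(t_{\tau_1})\in R^\zeta_3.$$
  Thus $\pi$ is $\zeta$-certified. There are two possibilities.
  \begin{itemize}
  \item If $\sigma(\kappa_0)=\kappa_1$, then $\rho\restr H_1$ is the
    identity, and the induction hypothesis gives
    $\rho[R^{\zeta'}_2]\sub R^{\zeta'}_3$. So $\rho$ satisfies (A1) for
    $1$ and (A2) for $2$.
  \item If $\sigma(\kappa_0)=\kappa_0$, then $\pi$ is a marker, and the
    induction hypothesis gives $\pi[G_1]\sub R^{\zeta'}_3$. Since
    $\zeta>\kappa_3$, we have $t_\pi\in R_{\id_3}$, and therefore
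    $\pi=e_{\rho(\kappa_1)}$ by Lemma \ref{marked}. So $\rho$ satisfies
    (A2) for $1$ and (A3) for $2$.
  \end{itemize}
  In both cases $\rho$ is active.

  \medskip
  {\bf Case 3:} (A3) holds. So $e=e_\beta$ exists,
  $e[G_1]\sub R^\zeta_3$, and $\sigma(q)=e(q')$ for some
  $q'\in R^\zeta_2$. Since $\lambda>\beta>\kappa_2$, we have
  $\lambda=\kappa_3$. The embedding $\rho=\tau'\circ e$ sends
  $\kappa_1$ to $\tau'(\beta)=\kappa_3$, so it is a point of level $2$.
  By (T3) it is enough to show that $\rho$ is active.

  If $\tau$ satisfies (S1), then $\cp(\tau')=\beta$. As $e$ maps $H_1$
  into $V_\beta$, the embeddings $\rho$ and $e$ agree on $H_1$. So
  $\rho(\kappa_0)=\kappa_2$ and
  $\rho[G_1]=e[G_1]\sub R^\zeta_3\sub R^{\zeta'}_3$, which is (A2).

  If $\tau$ satisfies (S2), then $m=2$ and $e=\sigma\restr H_2$, so
  $\rho=\sigma\circ\tau$. With $\tau_1=\tau\restr H_1$ we get
  $\rho\restr H_1=e\circ\tau_1$, and in particular
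  $\rho(\kappa_0)=\beta$. The induction hypothesis gives
  $\tau_1[G_1]\sub R^{\zeta'}_2$, so $\rho[G_1]\sub e[R^{\zeta'}_2]$.
  Together with $e[G_1]\sub R^{\zeta'}_3$ this is (A3).
\end{proof}

\section{Transfer properties}\label{sec:transfer}

\subsection{Quadruples}

\begin{proof}[Proof of Theorem \ref{main}]
  Since $j(\nu)=\nu$, it suffices to show that the conclusion holds in
  $N$. By the closure of $N$, the cardinals $\kappa_0,\dots,\kappa_3$
  are inaccessible in both models and $V_{\kappa_3+1}\sub N$. The
  cardinal $\kappa_4$ is inaccessible in $N$. We carry out Sections
  \ref{sec:forcing} and \ref{sec:master} inside $N$, and $\kappa_4^+$
  is understood in the sense of $N$. Then
  $j(\mbb{Q}_n)=\mbb{Q}_{n+1}$ for $n=1,2,3$. The maps
  $j_n=j\restr H_n$ for these $n$ belong to $N$, and $j_n$ is an
  $(n,n+1)$-shift there. Let
  $$t=(\emptyset,t_{j_1},t_{j_2},t_{j_3})\in\mbb{Q},\qquad
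  \mbb{C}={\rm Col}(\nu,\kappa_1).$$
  The required forcing is $\mbb{C}\times\mbb{P}$ below the condition
  $(\emptyset,t)$. It is $\nu$-directed-closed by Lemma \ref{directed}.

  Let $C\times G$ be generic for $\mbb{C}\times\mbb{Q}$ over $N$, and
  assume $t\in R$. By Lemma \ref{projection} it is enough to verify the
  conclusion in all models $N[C\times R]$ that arise in this way. For
  $1\leq n\leq4$, the poset $\mbb{C}\times\mbb{Q}$ is the product of a
  poset of size $\kappa_n$ and a $\kappa_n^+$-closed poset. So it
  preserves $\kappa_n^+$, and every subset of $\kappa_n$ is added by
  the small factor. It is also $\nu$-closed and has size $\kappa_4$.
  Together with Lemma \ref{projection} this shows that $N[C\times R]$
  and $N[C\times G]$ have the same cardinals, that
  \begin{equation}\label{eq:cardinals}
    |\kappa_1|=\nu\quad\text{and}\quad
    \kappa_n^+=\nu^{+n}\quad(1\leq n\leq4)
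  \end{equation}
  in both models, and that ${\rm GCH}$ is preserved.

  Since $t\in R$, the shifts $j_1,j_2,j_3$ are
  $(\kappa_4+1)$-certified. Theorem \ref{master} gives
  \begin{equation}\label{eq:lift}
    j[G_n]\sub R_{n+1}\quad(n=1,2,3).
  \end{equation}
  In $V$, define
  $$X=\{j(f)(a):f\text{ is a function on }H_0\text{ and }a\in H_1\},
  \qquad Y=X\cap\kappa_4^+.$$
  Then $X$ is an elementary submodel of $N$ that includes $H_1$ and the
  range of $j$. In particular $\kappa_0,\dots,\kappa_4$ and
  $\mbb{C}\times\mbb{P}$ are in $X$, and
  $\mbb{C}\times\mbb{Q}_1\sub X$.

  \begin{claim}\label{sizes}
    $Y\in N$, $|Y\cap\kappa_1^+|=\kappa_1$, and
    $|Y\cap\kappa_{n+1}^+|=\kappa_n^+$ for $n=1,2,3$.
  \end{claim}
  \begin{proof}
    Every element of $Y\cap\kappa_{n+1}^+$ has the form $j(f)(a)$ with
    $f:H_0\to\kappa_n^+$. For $n=0$ each such $f$ is bounded, so
    $$\kappa_1\sub Y\cap\kappa_1^+\sub\sup j[\kappa_0^+]<\kappa_1^+.$$
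    For $n\geq1$ there are only $\kappa_n^+$ pairs $(f,a)$, while
    $j[\kappa_n^+]\sub Y\cap\kappa_{n+1}^+$. The closure of $N$ shows
    that $Y\in N$ and that these cardinalities are the same in $N$.
  \end{proof}

  \begin{claim}\label{closed}
    If $\dot x\in X$ is a $\mbb{C}\times\mbb{P}$-name for an ordinal
    below $\kappa_4^+$, then its value under $C\times R$ is in $Y$.
  \end{claim}
  \begin{proof}
    The set $D$ of conditions that decide $\dot x$ in
    $\mbb{C}\times\mbb{P}$ belongs to $X$. By Lemma \ref{projection} it
    is dense open in $\mbb{C}\times\mbb{Q}$. Let $D'$ be the set of all
    $r\in\mbb{Q}_2\times\mbb{Q}_3\times\mbb{Q}_4$ such that
    $\{s\in\mbb{C}\times\mbb{Q}_1:(s,r)\in D\}$ is dense. The product
    $\mbb{Q}_2\times\mbb{Q}_3\times\mbb{Q}_4$ is $\kappa_1^+$-closed
    and $|\mbb{C}\times\mbb{Q}_1|=\kappa_1$, so $D'$ is dense open.
    Also $D'\in X$. We can therefore write $D'=j(f)(a)$, where
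    $a\in H_1$ and every value of $f$ is a dense open subset of
    $\mbb{Q}_1\times\mbb{Q}_2\times\mbb{Q}_3$.

    This last poset is $\kappa_0^+$-closed, so
    $E=\bigcap_{b\in H_0}f(b)$ is dense in it, and $E\in N$. Choose
    $p\in E\cap(G_1\times G_2\times G_3)$. Then $j(p)\in D'$, so there
    is $s\in C\times G_1$ with $(s,j(p))\in D$. By (\ref{eq:lift}), the
    condition $(s,j(p))$ belongs to $C\times R$. It also belongs to
    $X$, and hence so does the value that it forces on $\dot x$.
  \end{proof}

  By the maximal principle, $N$ has a $\mbb{C}\times\mbb{P}$-name
  $\dot{\mathfrak{A}}$ for a structure on $\kappa_4^+$, in a countable
  language and with Skolem functions, which is forced to be a
  counterexample to $\CC(\nu)$ if there is one. By elementarity we can
  choose $\dot{\mathfrak{A}}\in X$. Claim \ref{closed} shows that, in
  $N[C\times R]$, the set $Y$ is closed under the functions of this
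  structure, so it is an elementary substructure. By Claim \ref{sizes}
  and (\ref{eq:cardinals}), $|Y\cap\nu^{+(i+1)}|=\nu^{+i}$ for all
  $i<4$. So the structure is not a counterexample, and $\CC(\nu)$ holds
  in $N[C\times R]$.
\end{proof}

Once the quadruple is available, standard arguments give all the other
patterns of cardinalities that can occur at these cardinals.

\begin{corollary}\label{patterns}
  Assume $\CC(\nu)$ and write $\nu_i=\nu^{+i}$. Let $m_0=0$ and
  $m_{i+1}-m_i\in\{0,1\}$ for $i<4$. Then every structure on $\nu_4$
  has an elementary substructure $Y$ with $|Y\cap\nu_i|=\nu_{m_i}$ for
  all $i\leq4$.
\end{corollary}
\begin{proof}
  Expand the structure by Skolem functions, by constants for
  $\nu_0,\dots,\nu_3$, and by functions that code a bijection between
  $\nu_i$ and $\gamma$ for each $\gamma\in[\nu_i,\nu_{i+1})$. Then every
  elementary substructure $Y$ satisfies
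  \begin{equation}\label{eq:step}
    |Y\cap\nu_{i+1}|\leq|Y\cap\nu_i|^+.
  \end{equation}
  Call $a$ a repetition if $m_a=m_{a-1}$. Suppose first that $a$ is the
  only repetition. Use $\CC(\nu)$ to find $Y$ which, for each Skolem
  term $f$, is also closed under
  $$\bar y\longmapsto
  \sup\bigl(\nu_a\cap\{f(\bar x,\bar y):\bar x\in\nu_{a-1}^{<\omega}\}\bigr).$$
  The Skolem hull of $Y\cup\nu_{a-1}$ is bounded below $\nu_a$, so by
  (\ref{eq:step}) it has the required cardinalities. By restriction,
  the same holds for structures on $\nu_n$ when $a\leq n\leq4$.

  In general, use induction on the number of repetitions. Let $a$ be a
  repetition, and obtain $m'$ from $m$ by adding $1$ to $m_i$ for all
  $i\geq a$. Take a substructure $Y'$ with the pattern $m'$. Copy it
  onto $\nu_{m'_4}$, and add bijections between $\nu_{m'_i}$ and the
  copy of $Y'\cap\nu_i$ for $i\leq4$. An elementary substructure of the
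  copy with a single repetition at $m'_a$ corresponds to a substructure
  of $Y'$ with the pattern $m$.
\end{proof}

By (\ref{eq:step}), no other pattern is possible. So for $\nu=\omega$,
Theorem \ref{main} gives one model of all the relations
$(\aleph_4,\aleph_3,\aleph_2,\aleph_1)\cc
(\aleph_{m_4},\aleph_{m_3},\aleph_{m_2},\aleph_{m_1})$ that are not
refutable in ${\rm ZFC}$.

Our argument does not cover tuples of length five or more. With one
more level, points of kind (3) in the chart would themselves be applied
to $j$. The resulting embeddings send an ordinal strictly between
$\kappa_2$ and $\kappa_3$ to $\kappa_3$, and Definition \ref{recursion}
has no clause for them.

\subsection{Martin's Maximum and game reflection}\label{subsec:MM}

\begin{corollary}\label{MM}
  Assume the hypothesis of Theorem \ref{main}, and suppose that there
  is a supercompact cardinal below $\kappa_0$. Then
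  $$(\aleph_6,\aleph_5,\aleph_4,\aleph_3)\cc
  (\aleph_5,\aleph_4,\aleph_3,\aleph_2)$$
  is independent of ${\rm MM}$, and it is consistent with ${\rm GRP}$.
\end{corollary}
\begin{proof}
  By \cite{FMS}, ${\rm MM}$ can be forced by a poset of size less than
  $\kappa_0$. The embedding $j$ lifts to this extension and keeps its
  closure. Now apply Theorem \ref{main} with $\nu=\omega_2$. The
  resulting model satisfies $\CC(\aleph_2)$, and it satisfies
  ${\rm MM}$ by Theorem \ref{larson}. On the other hand,
  $\CC(\aleph_2)$ implies $(\aleph_4,\aleph_3)\cc(\aleph_3,\aleph_2)$,
  so it fails in the model of Theorem \ref{koenig}(1). For ${\rm GRP}$,
  start with the Levy collapse of the supercompact cardinal and use
  Theorem \ref{koenig}(2).
\end{proof}

For ${\rm MM}$, the cardinal $\aleph_2$ cannot be lowered. Both
$\CC(\aleph_0)$ and $\CC(\aleph_1)$ imply
$(\aleph_3,\aleph_2)\cc(\aleph_2,\aleph_1)$, which Foreman and Magidor
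\cite{FM} showed to be false under ${\rm PFA}$. We end by observing
that stationary reflection alone rules out $\CC(\aleph_0)$, and even
its restriction to triples.

\begin{lemma}\label{nonreflect}
  If $(\omega_3,\omega_2,\omega_1)\cc(\omega_2,\omega_1,\omega)$, then
  there is a stationary $S\sub[\omega_2]^\omega$ such that
  $S\cap[\gamma]^\omega$ is non-stationary in $[\gamma]^\omega$ for all
  $\gamma\in[\omega_1,\omega_2)$.
\end{lemma}
\begin{proof}
  Let $\theta$ be large and regular. Take $Z\prec H(\theta)$ with
  $|Z\cap\omega_{i+1}|=\aleph_i$ for $i<3$, and let $M$ be its
  transitive collapse. Then $\omega_1^M$ is countable,
  $\omega_2^M=\omega_1$ and $\omega_3^M=\omega_2$. So $M$ contains a
  set $A\sub\omega_2$ that codes bijections
  $h_\gamma:\omega_1\to\gamma$ for all $\gamma\in[\omega_1,\omega_2)$.
  By condensation, every real of $L[A]$ lies in some
  $L_\alpha[A\cap\xi]$ with $\alpha,\xi<\omega_2$, and therefore in
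  $M$. So a real coding the ordinal $\omega_1^M$ is not in $L[A]$. By
  Theorem \ref{gitik}, $S=[\omega_2]^\omega\setminus L[A]$ is
  stationary. For each $\gamma$, the sets $h_\gamma[\xi]$ with
  $\omega\leq\xi<\omega_1$ form a club in $[\gamma]^\omega$ disjoint
  from $S$.
\end{proof}

Since ${\rm GRP}$ implies that every stationary subset of
$[\omega_2]^\omega$ reflects to some such $\gamma$, it is incompatible
with $\CC(\aleph_0)$.

\end{document}
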